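\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\dR}{\mathrm{dR}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

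\begin{document}

\title[Anomalous primes]{On anomalous primes of abelian varieties with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety with real multiplication over a number field. We show that $A$ has $O(x^{1-\delta})$ anomalous primes of norm at most $x$, for some $\delta>0$. In particular, the anomalous primes of every modular Jacobian $J_0(N)$ have density zero. For non-CM $A$, the same bound holds for the primes at which a given matrix coefficient of the crystalline Frobenius takes a given value modulo $p$. The results are unconditional. They come from a larger sieve on Kuga--Satake varieties of large dimension.
\end{abstract}

\maketitle

\section{Introduction}

Fix $\Qb\subset\C$ and a number field $K\subset\Qb$. For a finite place $v$ of $K$, write $\F_v$ for its residue field and $p_v$ for its residue characteristic. An abelian variety $A/K$ of dimension $g$ has \emph{real multiplication} if $\End_K(A)\otimes\Q$ contains a totally real field $F$ of degree $g$. Let $\cO$ be the ring of integers of $F$. The commutant of $F$ in $\End(A_{\Qb})\otimes\Q$ is either $F$ or a CM field of degree $2g$. In the first case $A$ is called \emph{non-CM}.

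At a good place $v$, the Frobenius endomorphism of the reduction $A_v$ has a trace $a_v\in\cO$ over $F$, and
\[
\#A_v(\F_v)=N_{F/\Q}(1-a_v+\#\F_v).
\]
Following Mazur \cite{Ma72}, we call $v$ \emph{anomalous} if $p_v$ divides $\#A_v(\F_v)$. Equivalently, $a_v\equiv1$ modulo some prime of $F$ above $p_v$. These primes are exceptional in Mazur's study of rational points in cyclotomic towers. A congruence of the same kind singles out the exceptional primes in the deformation theory of newforms of weight two \cite{We04}.

The usual way to show that a set of primes is sparse is to confine its Frobenius elements to a nowhere dense subvariety of an $\ell$-adic monodromy group. Serre \cite{Se81} treated the primes with a given Frobenius trace in this way. Hui \cite{Hu25} treated the supersingular primes of all non-CM abelian varieties and K3 surfaces. The method saves a power of $\log x$. It saves a power of $x$ given a zero-free half-plane, as in the recent preprints \cite{OAI26},\cite{Li26}. For the supersingular primes of a non-CM elliptic curve over $\Q$, Elkies \cite{El91} obtained the bound $O(x^{3/4})$ by a different argument, based on endomorphisms of small degree.

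A congruence modulo a prime above $p_v$ is not an $\ell$-adic condition. For $g\leq2$ the Weil bound converts it into finitely many such conditions, as in the argument of Katz and Ogus \cite{Og82}. For $g\geq3$ this fails, because $N_{F/\Q}(a_v-1)/p_v$ can be as large as $p_v^{g/2-1}$; see \cite{WZ25} for what such norm estimates give on ordinary primes. Algebraization theorems do detect congruences modulo $p$ \cite{CC85},\cite{Bo01},\cite{Ta18},\cite{WYZ26}, but they show only that a congruence fails for infinitely many primes, or for a positive proportion of them. To our knowledge, the density of the anomalous primes was not known to be zero for general $A$ with real multiplication and $g\geq3$.

We prove that it is zero in every dimension, with a power saving.

\begin{thm}\label{main1}
Let $A/K$ be an abelian variety with real multiplication by $F$, and let $c\in\cO$ be nonzero. There is $\delta>0$ such that
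\[
\#\{v:~\#\F_v\leq x,~~p_v\mid N_{F/\Q}(a_v-c)\}=O(x^{1-\delta})\quad\text{as }x\to\infty.
\]
In particular, $A$ has $O(x^{1-\delta})$ anomalous primes of norm at most $x$.
\end{thm}

Since $J_0(N)$ is isogenous over $\Q$ to a product of abelian varieties with real multiplication attached to newforms, we obtain the following.

\begin{cor}
For every $N$ there is $\delta>0$ such that $p\nmid\#J_0(N)(\F_p)$ for all but $O(x^{1-\delta})$ primes $p\leq x$. Equivalently, a newform $f$ of weight two on $\Gamma_0(N)$ satisfies $a_p(f)\not\equiv1$ modulo every prime above $p$, with $O(x^{1-\delta})$ exceptions $p\leq x$.
\end{cor}

For non-CM $A$, Theorem \ref{main1} is a case of a result on the whole Frobenius matrix, valid for places of any degree. Suppose that $K$ is Galois over $\Q$ and contains all conjugates of $F$. Then $H^1_{\dR}(A/K)$ is the sum of planes $H_\tau$ indexed by the embeddings $\tau:F\to K$. For almost all $v$, let $\sigma_v\in\operatorname{Gal}(K/\Q)$ be the Frobenius element. The absolute Frobenius $\varphi_v$ of $H^1_{\dR}(A_v/\F_v)$ kills $\Fil^1$ and maps the reduction of $H_{\tau}$ to that of $H_{\sigma_v\tau}$.

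\begin{thm}\label{main2}
Let $A/K$ be as above and non-CM. Let $\theta\in H_{\tau'}\setminus\Fil^1$, let $\eta$ be a nonzero linear form on $H_\tau$, and let $c\in K$. There is $\delta>0$ such that
\[
\#\{v:~p_v\leq x,~~\sigma_v\tau'=\tau,~~\eta(\varphi_v\theta)\equiv c \bmod v\}=O(x^{1-\delta})\quad\text{as }x\to\infty.
\]
\end{thm}

Our concern is with $c\neq0$. We allow $c=0$ because the same proof covers it. Up to finitely many exceptions, the supersingular primes of $A$ lie in finitely many of the sets with $c=0$.

The proof has three steps. First, we construct many points of height $O(\log x)$ on a fixed variety. They are abelian varieties isogenous to a large power of $A\times A^\sigma$, with some marked endomorphisms of de Rham homology ($\S4$). Second, a lower bound for linear forms in periods ($\S3$) shows that these points impose independent conditions on forms of degree $O(x^{1-\delta})$. Third, at each prime that we count, Frobenius produces new isogenies, and most of the points become congruent to one another ($\S5$). The product formula then bounds the number of such primes ($\S2$).

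The last step is Gallagher's larger sieve \cite{Ga71} in several variables, in the determinantal form familiar from \cite{HB02}. Frobenius congruences in determinants also underlie the recent work on Landau--Siegel zeros described in \cite{Ba26}. The Clifford algebra construction is that of Kuga and Satake \cite{KS67}. The exponent $\delta$ is small, and we do not compute it. The method requires real multiplication and does not apply to general abelian varieties.

\section{The larger sieve and interpolation}

\subsection{}
Let $h$ be the absolute logarithmic height on $\PP^R(\Qb)$. Let $w$ be a place of $\Qb$ above $p$. Two points are \emph{congruent at $w$} if they have coordinate vectors of $w$-adic norm one whose difference has norm at most $|p|_w$.

\begin{lemma}\label{sieve}
Let $y_1,\dots,y_M\in\PP^R(\Qb)$ have height at most $h_0$ and impose independent conditions on forms of degree $D$. Let $\cP$ be a finite set of finite places of $K$. Suppose that at every place of $\Qb$ above $\cP$ the points fall into at most $M/2$ congruence classes. Then
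\[
\sum_{v\in\cP}\log p_v\leq2[K:\Q](Dh_0+\log M).
\]
\end{lemma}

\begin{proof}
Choose coordinate vectors, and $M$ monomials $f_j$ of degree $D$ with $\Delta=\det(f_j(y_i))\neq0$. The ratio $|\Delta|_w/\prod_i\|y_i\|_w^D$ does not depend on the coordinate vectors. It is at most $M!$ at infinite places and at most $1$ at finite places. Above $v\in\cP$ it is at most $|p_v|_w^{M/2}$, as one sees by subtracting one row of each congruence class from the other rows of that class. The places above $v$ have total weight at least $1/[K:\Q]$ in the product formula for $\Delta$, and the bound follows.
\end{proof}

\subsection{}
Throughout the paper, $0<\delta<1/100$ is fixed, $x$ is large, and
\begin{equation}\label{par}
s=\lceil x^{1/2}\rceil,\qquad \mu=\lceil x^\delta\rceil,\qquad m=s\mu,\qquad k=\mu^2.
\end{equation}
Implied constants may depend on all fixed data, but not on $x$ or on the varying place $v$.

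Fix a lattice $\Gamma\subset\C^d$, a $\C$-linear form $\lambda$ on $\C^d$, and $c\in\C$. Put
\[
\mathcal Z=\{(z,\overline{\lambda(z)}-cY):~z\in\Gamma,~Y\in\Z,~0\leq Y\leq\mu\}\subset\C^{d+1}.
\]
Consider the following condition, with $C$ independent of $x$.
\begin{itemize}
\item[$(*)$] For each large $x$ there is an entire function $\Pi$ on $\C^d$, with $\Pi(0)=1$ and $|\Pi(z)|\leq e^{C|z|}$, that vanishes at every nonzero $z\in\Gamma$ satisfying $|z|\leq k^3$ and $|\lambda(z)|\leq x^{-1/16}$.
\end{itemize}

\begin{prop}\label{interp}
Assume $(*)$. Let $\cY\subset\PP^R_\C$ be a smooth quasi-projective variety, and let $\Theta$ be a holomorphic map from a neighbourhood of a point $y_*\in\cY$ to $(\C^{d+1})^n$. There is a neighbourhood $U$ of $y_*$, independent of $x$, with the following property. Points of $U$ whose images under $m\Theta$ are distinct and lie in $\mathcal Z^n$ impose independent conditions on forms of some degree $D\ll x^{1-2\delta}$.
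\end{prop}

\begin{proof}
Put $T=x^{1/4}$ and define the entire function
\[
G(Q)=(4\pi T)^{-1/2}\int_{|u|\leq x^{1/3}}e^{-u^2/4T}\cos(u\sqrt Q)\,du.
\]
The integral over all of $\R$ would give $e^{-TQ}$. Hence
\begin{equation}\label{G}
G(Q)=e^{-TQ}+O(\exp(-x^{5/12}/8))\qquad\text{if }|\operatorname{Im}\sqrt Q|\ll\mu.
\end{equation}
Also $\log|G(Q)|\leq x^{1/3}|Q|^{1/2}$ for all $Q$.

Write a point of $\mathcal Z$ as $P=(z,\xi)$ with $\xi=\overline{\lambda(z)}+b$ and $b\in c\Z$. Give it the weight
\[
\rho(P)=\exp(-|z|^2/2k^2-T|b|^2/2)\leq1.
\]
For $P_0=(z_0,\xi_0)\in\mathcal Z$ define an entire function on $\C^{d+1}$ by
\[
f_{P_0}(z,\xi)=\exp(z\cdot\bar z_0/k^2)\,\Pi(z-z_0)\,G(Q),\qquad Q=(\xi-\overline{\lambda(z_0)})(\lambda(z)-\bar\xi_0).
\]
We claim that for $P,P_0\in\mathcal Z$,
\begin{equation}\label{peak}
\rho(P)\rho(P_0)f_{P_0}(P)=\mathbf 1_{P=P_0}+O(e^{-k}).
\end{equation}
With $l=\lambda(z-z_0)$ we have $Q=(\bar l+b)(l-\bar b_0)$. Since $b,b_0\ll\mu$, this gives $|\operatorname{Im}\sqrt Q|\ll\mu$. Moreover
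\[
\operatorname{Re}Q+\tfrac12(|b|^2+|b_0|^2)=|l|^2+\operatorname{Re}(l(b-b_0))+\tfrac12|b-b_0|^2\geq\tfrac16(|l|^2+|b-b_0|^2).
\]
The case $P=P_0$ follows from \eqref{G}. For $P\neq P_0$, the absolute value of the left side of \eqref{peak} is at most
\[
e^{-|z-z_0|^2/2k^2}\,|\Pi(z-z_0)|\,\Big(e^{-T(|l|^2+|b-b_0|^2)/6}+O(\exp(-x^{5/12}/8))\Big).
\]
If $|z-z_0|>k^3$, the product of the first two factors is at most $e^{-k^4/4}$. Otherwise that product is at most $e^{Ck^3}$. The last factor is $O(\exp(-x^{1/8}/6))$ unless $b=b_0$ and $|l|\leq x^{-1/16}$, and in that remaining case $\Pi(z-z_0)=0$. This proves \eqref{peak}.

Choose affine coordinate functions of $\PP^R$ that form a local chart of $\cY$ at $y_*$. In this chart, fix a closed polydisc centred at $y_*$ on which $\Theta$ is holomorphic. Let $U$ be the polydisc of half the radius. Let $y_1,\dots,y_M\in U$ be as in the statement, with $m\Theta(y_i)=(P_{i1},\dots,P_{in})$. Then $|P_{ij}|\ll m$, so $M\leq x^{O(1)}$. Put
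\[
f_i(y)=\prod_{j=1}^nf_{P_{ij}}(m\Theta_j(y)),\qquad\rho_i=\prod_{j=1}^n\rho(P_{ij}).
\]
By \eqref{peak}, the matrix $(\rho_i\rho_{i'}f_i(y_{i'}))$ differs from the identity by $O(e^{-k})$ in each entry. On the larger polydisc,
\[
\log|f_i|\leq O(m^2/k^2+m+x^{1/3}m)=O(x^{1-2\delta}).
\]
By Cauchy's estimates, a Taylor polynomial of degree $D\ll x^{1-2\delta}$ approximates $f_i$ on $U$ to within $e^{-k}$. If the $f_i$ are replaced by these polynomials, the matrix is still diagonally dominant, hence invertible.
\end{proof}

\section{Periods}

\subsection{}\label{setup}
In $\S\S3$--$5.2$ we work in the setting of Theorem \ref{main2}. We may enlarge $K$, keeping it Galois, and we may discard finitely many places.

Let $V=H_1(A(\C),\Q)$, a plane over $F$. The trace of a suitable $F$-bilinear alternating form on $V$ is a polarization, and we assume that it is defined over $K$. Fix $\sigma\in\operatorname{Gal}(K/\Q)$ with $\sigma\tau'=\tau$. It suffices to bound the set $\cP$ of places $v$ with
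\[
\sigma_v=\sigma,\qquad x^{1/2}\leq p_v\leq x,\qquad p_v\nmid m,\qquad\eta(\varphi_v\theta)\equiv c\bmod v.
\]
Let $A'=A^\sigma$, with the conjugate polarization and action of $F$. Put
\[
V'=H_1(A'(\C),\Q),\qquad E=\Hom_F(V,V').
\]
For $X\in E$ let $X^\dagger:V'\to V$ be its adjoint. Both $X^\dagger X$ and $XX^\dagger$ equal a scalar $q(X)\in F$, the determinant of $X$. Thus $E$ is a nondegenerate quadratic space of dimension four over $F$. We write $(\ ,\ )$ for the bilinear form with $(X,X)=q(X)$. Fix an $\cO$-lattice $\Lambda\subset E$ containing all elements of $E$ that preserve integral homology.

The comparison isomorphism identifies $E\otimes_\Q\C$ with $E_{\dR}\otimes_K\C$, compatibly with $q$, where
\[
E_{\dR}=\Hom_{F\otimes K}(H_1^{\dR}(A/K),H_1^{\dR}(A'/K)).
\]
For each $\iota:F\to K$, choose a generator $\omega_\iota$ of $\Fil^1H^1_{\dR}(A'/K)_\iota$ and a basis $\eta_{\iota1},\eta_{\iota2}$ of $H_1^{\dR}(A/K)_\iota$. Regard $\eta$ as a vector in $H_1^{\dR}(A/K)_\tau$. Define $K$-linear forms on $E_{\dR}$ by
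\[
\zeta(X)=(\zeta_1(X),\dots,\zeta_{2g}(X))=(\langle\omega_\iota,X\eta_{\iota j}\rangle)_{\iota,j},\qquad\psi(X)=\langle\theta^\sigma,X\eta\rangle.
\]
For $v\in\cP$ and $p=p_v$, the relative Frobenius is an $F$-linear isogeny $\pi:A_v\to A'_v$ with $q(\pi)=p$. Pull-back by $\pi$ kills the $\omega_\iota$ and sends $\theta^\sigma$ to $\varphi_v\theta$. So its de Rham realization satisfies
\begin{equation}\label{rel}
\zeta(\pi)\equiv0,\qquad\psi(\pi)\equiv c\pmod v.
\end{equation}

\subsection{}
The form $\omega_\iota$ is injective on the real plane $V'\otimes_{F,\iota}\R$. Hence $\zeta:E\otimes\R\to\C^{2g}$ is an $\R$-linear isomorphism, and $\Gamma=\zeta(\Lambda)$ is a lattice. Write $\theta^\sigma=a\omega_\tau+b\bar\omega_\tau$, where $b\neq0$ because $\theta\notin\Fil^1$. For $X\in E\otimes\R$ we get
\begin{equation}\label{conj}
\psi(X)=\lambda'(\zeta(X))+\overline{\lambda(\zeta(X))},
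\end{equation}
where the $\C$-linear forms $\lambda,\lambda'$ are defined by
\[
\lambda(\zeta(X))=\bar b\,\langle\omega_\tau,X\bar\eta\rangle,\qquad\lambda'(\zeta(X))=a\,\langle\omega_\tau,X\eta\rangle.
\]

We use two results from transcendence theory.
\begin{enumerate}
\item[(W)] (W\"ustholz \cite{Wu89}; see \cite{HW22}.) Put $\mathcal R=\End(A_{\Qb})\otimes\Qb$. The period pairing $H^1_{\dR}(A/\Qb)\otimes_{\mathcal R}H_1(A(\C),\Qb)\to\C$ is injective.
\item[(G)] (Gaudron \cite{Ga05}.) Let $u$ be a logarithm of an algebraic point of a commutative algebraic group over $\Qb$, and fix a basis of the Lie algebra over $\Qb$. For each $d$ there is $C$ such that every linear form $L$ with $L(u)\neq0$, whose coefficients have degree at most $d$ and exponential height at most $B\geq2$, satisfies $|L(u)|\geq B^{-C}$.
\end{enumerate}

Fix an $F$-basis of $V$ consisting of integral cycles. Let $\eta_1,\eta_2$ be the coordinates of $\eta$ in $V\otimes_{F,\tau}\C$.

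\begin{lemma}\label{dioph}
There is $C$ such that $|\tau(Q)(\eta_1,\eta_2)|\geq B^{-C}$ for every nonzero binary quadratic form $Q$ over $\cO$ whose coefficients have all conjugates bounded by $B\geq2$.
\end{lemma}

\begin{proof}
Let $\theta_0\in H_\tau$ span the kernel of $\eta$. Its two periods along our basis are proportional to $(\eta_2,-\eta_1)$. Let $1_\tau\in F\otimes\Qb$ be the idempotent of $\tau$. Since $A$ is non-CM, we have $1_\tau\mathcal R1_\tau=\Qb$. As $\mathcal R$ is semisimple, the tensor product over $\Qb$ of the two $\tau$-components embeds in the tensor product in (W). So the two periods of $\theta_0$ are linearly independent over $\Qb$.

Now $\tau(Q)$ is a product of two linear forms with coefficients of degree at most $2g$ and exponential height $B^{O(1)}$. Apply (G) to each factor, taking for the group the square of the universal vector extension of $A$, and for $u$ our pair of cycles.
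\end{proof}

\begin{lemma}\label{star}
If $\delta$ is small enough, then $(\Gamma,\lambda)$ satisfies $(*)$.
\end{lemma}

\begin{proof}
Call $X\in\Lambda$ \emph{small} if $|\zeta(X)|\leq k^3$ and $|\lambda(\zeta(X))|\leq x^{-1/16}$. Suppose that $X_1,X_2$ are small and independent over $F$. Consider the quadratic form $Q(z)=\det(X_1z,X_2z)$ on $V$. Its coefficients lie in a fixed fractional ideal and are $O(k^6)$. The vectors $X_i\bar\eta$ have length $O(k^3)$ and are within $O(x^{-1/16})$ of the line $\ker\omega_\tau$. Therefore
\[
|\tau(Q)(\eta_1,\eta_2)|=|\tau(Q)(\bar\eta_1,\bar\eta_2)|\ll k^3x^{-1/16}.
\]
For small $\delta$, Lemma \ref{dioph} forces $Q=0$. Then $X_1$ has rank one, since otherwise $X_1^{-1}X_2$ would be a scalar. So $X_1\bar\eta$ is a complex multiple of a real vector, and
\[
|X_1\bar\eta|\ll|\langle\omega_\tau,X_1\bar\eta\rangle|\ll x^{-1/16}.
\]
This contradicts Lemma \ref{dioph}, applied to the square of a nonzero coordinate of $X_1$.

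Thus all small elements lie on one line $FX_0$. The lattice $\zeta(FX_0\cap\Lambda)$ has rank $g$ and minimum $\gg1$. The standard Hermitian product is real on it, because $F$ acts on each coordinate $\zeta_i$ by real scalars. The coordinates with respect to a reduced basis therefore extend to $\C$-linear forms $l_1,\dots,l_g$ on $\C^{2g}$ of norm $O(1)$. Take $\Pi=\prod_i\sin(\pi l_i)/(\pi l_i)$.
\end{proof}

From now on $\delta$ is fixed as in Lemma \ref{star}.

\section{Kuga--Satake varieties}

\subsection{}
Let $n$ be a large integer, to be chosen in terms of $g$ and $\delta$. Put $r=40g+4$. Let $e_0,\dots,e_{n+r}$ be orthonormal vectors, and form the quadratic spaces
\[
E^+=E\oplus Fe_0,\qquad N=Fe_1\oplus\dots\oplus Fe_{n+r},\qquad\cV=E^+\oplus N.
\]
Let $\mathrm{Cl}$ be the Clifford algebra over $\Q$ generated by the $e_i$, with the inner product for which the monomials are orthonormal. Then
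\[
S=(V\oplus V')\otimes_\Q\mathrm{Cl}
\]
is the rational homology of a power of $A\times A'$, with the product polarization. Let $X\in E$ and $e_i$ act on $S$ by
\[
\begin{pmatrix}0&X^\dagger\\X&0\end{pmatrix}\otimes1\qquad\text{and}\qquad\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes e_i.
\]
Every $z\in\cV$ then acts by a self-adjoint operator with square $q(z)$. So $\Spin(\cV)$ acts symplectically on $S$. The same formulas apply in the de Rham and $\ell$-adic realizations. Elements of $N$ act by morphisms of Hodge structures.

Choose a self-dual lattice $S_\Z\subset S$ with a symplectic basis. It defines a principally polarized abelian variety $B_0$ with level $3$ structure. This variety is isogenous to a power of $A\times A'$ over a number field independent of $x$.

Define $u_1,\dots,u_{2g},u\in E_{\dR}$ by $\Tr_{F/\Q}(X,u_i)=\zeta_i(X)$ and $\Tr_{F/\Q}(X,u)=\psi(X)$. Each of them lies in a single eigenspace of $F$. Put
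\[
u_0=u-(c/s)1_\tau e_0\in E^+\otimes\C.
\]
These vectors act on $H_1^{\dR}(B_0)$ by endomorphisms defined over a fixed number field.

Let $\mathcal A/\Z[1/3]$ be the moduli scheme of principally polarized abelian varieties of dimension $\dim B_0$ with level $3$ structure. Let $\cH$ be the de Rham homology of the universal family. Let $\cY$ be the total space of $\End(\cH)^{2g+1}$, with a fixed immersion in $\PP^R_{\Z[1/3]}$. Put $y_*=(B_0,u,u_1,\dots,u_{2g})\in\cY(\Qb)$.

Near $y_*$, the comparison isomorphism identifies $\cH$ holomorphically with the constant bundle $S\otimes\C$. A point of $\cY$ near $y_*$ thus gives $2g+1$ elements $U_0,\dots,U_{2g}$ of $\End(S\otimes\C)$. Extend the linear form $\Tr_{F/\Q}(\,\cdot\,,e_j)$ from $\cV\otimes\C$ to a linear form $e_j^*$ on $\End(S\otimes\C)$. Define $\Theta=(\Theta_1,\dots,\Theta_n)$ by
\[
\Theta_j=\big(z_j,~e_j^*(U_0)-\lambda'(z_j)\big),\qquad z_j=(e_j^*(U_1),\dots,e_j^*(U_{2g})).
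\]
Let $U$ be the neighbourhood of $y_*$ given by Proposition \ref{interp}.

\subsection{}
Put $\varepsilon=1$ if $c\neq0$, and $\varepsilon=0$ if $c=0$. For a small constant $c_0>0$, let $\cT$ be the set of tuples $(X_j,Y_j)_{1\leq j\leq n}$ in $\Lambda\times\Z$ with
\[
|X_j|\leq c_0m,\qquad0\leq Y_j\leq\varepsilon c_0\mu,\qquad\sum_jY_jX_j=0.
\]
For fixed $(Y_j)$, the sum $\sum Y_jX_j$ takes $O((m\mu)^{4g})$ values on the tuples with $|X_j|\leq c_0m/2$. Taking differences in a largest fibre gives
\begin{equation}\label{size}
\#\cT\gg m^{4gn}\mu^{\varepsilon n}(m\mu)^{-4g}.
\end{equation}

\begin{lemma}\label{embed}
Let $c_0$ be small enough. Each element of $\cT$ determines an isometric embedding $t:E^+\to\cV$, as close to the inclusion as we wish at all real places, with the following properties.
\begin{enumerate}
\item[(i)] For $1\leq j\leq n$ and $z\in E$, we have $(tz,e_j)=(X_j,z)/m$ and $(te_0,e_j)=Y_j/\mu$.
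\item[(ii)] The image $t(m\Lambda\oplus\mu^\varepsilon\cO e_0)$ lies in a lattice independent of $x$ and $t$.
\item[(iii)] There is $\gamma_t\in\Spin(\cV)$ with $\gamma_tz\gamma_t^{-1}=tz$ for $z\in E^+$. It is the product of an element near $1$ and an element of the even Clifford algebra of $N$. There is a positive integer $d_t\leq x^{O(1)}$ such that $d_t\gamma_t^{\pm1}S_\Z\subset S_\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $F$-quadratic forms on $E$ form a $\Q$-vector space of dimension $10g$. Choose a basis $\chi_1^2,\dots,\chi_{10g}^2$ consisting of squares of $F$-linear forms. The map $\beta\mapsto q-q\circ\beta$ on $\End_F(E)\otimes\R$ is a submersion at the identity. So we can fix $\beta\in\End_F(E)$, arbitrarily near the identity, for which $q-q\circ\beta$ has positive coordinates in this basis. For small $c_0$, the form
\[
m^2(q-q\circ\beta)-\sum_j(X_j,\,\cdot\,)^2
\]
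also has positive coordinates, and their denominators are bounded. By the four-square theorem it equals $\sum_{i=1}^{40g}L_i^2$, where each $L_i$ is a rational multiple of one of the $\chi$'s, with bounded denominator. For $z\in E$ put
\[
tz=\beta z+\frac1m\sum_{j=1}^n(X_j,z)e_j+\frac1m\sum_{i=1}^{40g}L_i(z)e_{n+i}.
\]
If $\varepsilon=0$, put $te_0=e_0$. If $\varepsilon=1$, fix a rational number $\beta_0<1$ near $1$. Write $\mu^2(1-\beta_0^2)-\sum Y_j^2=\sum_{i=1}^4b_i^2$ with rational $b_i$ of bounded denominator, and put
\[
te_0=\beta_0e_0+\frac1\mu\sum_{j=1}^nY_je_j+\frac1\mu\sum_{i=1}^4b_ie_{n+40g+i}.
\]
The relation $\sum Y_jX_j=0$ makes $te_0$ orthogonal to $tE$. Hence $t$ is an isometry near the inclusion, and it satisfies (i) and (ii).

For (iii), suppose that $z'$ is near $z$ and $q(z')=q(z)\neq0$. The Clifford element $(z+z')z/2q(z)$ is near $1$, conjugates $z$ to $z'$, and commutes with the vectors orthogonal to both. Apply this successively to an orthogonal basis of $E^+$. We obtain an element $\gamma'$ of the even Clifford group that is near $1$ and induces $t$. Its norm $\nu\in F$ is near $1$.

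There is a $\Q$-basis of $F$ consisting of squares in which $1$ has positive coordinates: take squares near the coordinate vectors of $F\otimes\R$. So $\nu^{-1}=q(z)$ for some $z\in N$, again by the four-square theorem. Take $\gamma_t=\gamma'e_1z$. All the numbers used have exponential height $x^{O(1)}$, which gives $d_t$.
\end{proof}

We identify each element of $\cT$ with its embedding $t$. Transport the complex structure of $B_0$ by $\gamma_t$, keeping the lattice $S_\Z$ and its basis. This gives a point $B_t\in\mathcal A(\Qb)$ and a quasi-isogeny $\gamma_t:B_0\to B_t$ preserving the polarizations. Put
\[
y_t=(B_t,\gamma_tu_0\gamma_t^{-1},\dots,\gamma_tu_{2g}\gamma_t^{-1})\in\cY(\Qb).
\]

\begin{prop}\label{indep}
The points $y_t$, $t\in\cT$, have height $O(\log x)$ and impose independent conditions on forms of some degree $D\ll x^{1-2\delta}$.
\end{prop}

\begin{proof}
The even Clifford algebra of $N$ commutes with the complex structure of $B_0$ and with the $u_i$. Also $u_0\to u$ as $x\to\infty$. By Lemma \ref{embed}(iii), we can therefore arrange that all $y_t$ lie in $U$. By Lemma \ref{embed}(i), \eqref{conj}, and $m=s\mu$,
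\[
m\Theta_j(y_t)=\big(\zeta(X_j),~\overline{\lambda(\zeta(X_j))}-cY_j\big)\in\mathcal Z.
\]
These values determine $t$. Independence follows from Proposition \ref{interp} and Lemma \ref{star}.

For the heights, let $B$ be a polarized abelian variety over $\Qb$. We give $H_1^{\dR}(B)$ a norm at each place $w$. At an infinite place we take the Hodge norm. At a finite place we take the norm of the canonical lattice, the Lie algebra of the canonical vector extension of the semistable N\'eron model \cite{MM74}. Homomorphisms preserve these lattices. For $y=(B,U_0,\dots,U_{2g})\in\cY(\Qb)$ we have
\begin{equation}\label{height}
h(y)\ll1+|h_{\mathrm{Fal}}(B)|+\sum_i\sum_w\log^+\|U_i\|_w,
\end{equation}
where the places carry their usual weights. Indeed, the canonical lattices come from the canonical extension of $\cH$ to a toroidal compactification of the moduli stack over $\Z$ \cite[III.9, VI.4]{FC90}. If we use a continuous metric on that extension, then $h(y)$ is bounded by a constant times the sum of $1$, the height of the base point, and the last term of \eqref{height}. The Hodge metric has logarithmic singularities along the boundary. Using it instead costs at most another constant multiple of the height of the base point. Finally, that height is $O(1+|h_{\mathrm{Fal}}(B)|)$ by \cite[$\S3$]{Fa83}.

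The isogeny $d_t\gamma_t$ has degree $x^{O(1)}$, so $h_{\mathrm{Fal}}(B_t)=O(\log x)$. At infinite places $\gamma_t$ is an isometry, since it preserves the polarizations. At finite places $\|\gamma_t^{\pm1}\|_w\leq|d_t|_w^{-1}$. The $u_i$ have height $O(\log x)$. Hence \eqref{height} gives $h(y_t)\ll\log x$.
\end{proof}

\section{Reduction modulo $p$}

\subsection{}
We need three facts on lattices. The discriminant and the dual of an $\cO$-lattice are taken over $\Z$, with respect to $\Tr_{F/\Q}(\ ,\ )$. An $\cO$-lattice is \emph{integral} if $(\ ,\ )$ takes values in $\cO$ on it.

First, let $L$ be a $\Z_\ell$-lattice in a nondegenerate quadratic space, and let $W$ be a nondegenerate subspace. Up to units, we have the standard identity
\begin{equation}\label{perp}
\disc(L\cap W^\perp)=\disc(L)\disc(L^\vee\cap W).
\end{equation}
It holds because $L^\vee\cap W$ is dual to the projection of $L$ to $W$.

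\begin{lemma}\label{classes}
The totally positive definite integral $\cO$-lattices of rank $\nu$ and discriminant at most $\Delta\geq2$ fall into $O_{F,\nu}(\Delta^{\nu/2+1})$ isometry classes.
\end{lemma}

\begin{proof}
In such a lattice $J$, choose $z_i$ successively as a shortest vector outside the $F$-span of $z_1,\dots,z_{i-1}$. Minkowski's second theorem gives $\prod|z_i|^g\ll\disc(J)^{1/2}$. So $\bigoplus\cO z_i$ has bounded index in $J$, and it is enough to count the Gram matrices of the $z_i$. With the lengths $|z_i|\geq1$ in fixed dyadic ranges, their number is
\[
\ll\prod_{i\leq j}(|z_i||z_j|)^g\ll\Delta^{(\nu+1)/2}.
\]
There are $O((\log\Delta)^\nu)$ choices of ranges.
\end{proof}

\begin{lemma}\label{refl}
Let $L=L_0\oplus\langle z\rangle$ be an orthogonal sum of lattices over a discrete valuation ring in which $2$ is a unit. Suppose that $L_0$ is unimodular and that $q(z)$ has valuation $0$ or $1$. Then every element of the spin group that stabilizes $L$ lies in the Clifford algebra of $L$. If $L$ is unimodular, its isometries have unit spinor norm.
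\end{lemma}

\begin{proof}
If $e,e'\in L$ have the same unit norm, then one of $e\pm e'$ has unit norm. Apply this successively to an orthogonal basis of $L_0$. Every isometry of $L$ is then a product of reflections in vectors of $L$ of unit norm, and possibly one reflection in $z$. If the spinor norm is trivial, this last reflection can occur only when $q(z)$ is a unit. Both assertions follow.
\end{proof}

\subsection{}
Let $v\in\cP$, let $p=p_v$, and let $w$ be a place of $\Qb$ above $v$. Suppose that $p\nmid d_t$. The point $y_t$ is defined over the field generated by $B_0[3d_t^2]$ over a fixed number field. This field is unramified at $p$, and $y_t$ reduces to a point of $\cY(\overline\F_p)$. Two such points with the same reduction are therefore congruent at $w$.

\begin{prop}\label{collide}
For large $x$, the points $y_t$ with $p\nmid d_t$ have at most
\[
x^{C_1}(m^3\mu^\varepsilon x^{1/2})^{gn}
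\]
distinct reductions at $w$, where $C_1$ depends only on $g$.
\end{prop}

\begin{proof}
\emph{Step 1: a new endomorphism.} Let $\bar B_t$ and $\bar B_0$ denote the reductions at $w$. Put
\[
\alpha=\pi+\varepsilon se_0,\qquad W=N\oplus F\alpha.
\]
By the formulas of $\S4.1$, the space $W$ acts on $\bar B_0$ by self-adjoint quasi-endomorphisms. It is totally positive definite, since $q(\alpha)=p+\varepsilon s^2$. This integer is $O(x)$, and its valuation at $p$ is $0$ or $1$. Through the Tate modules we regard $\pi$ as an element of $\Lambda_\ell=\Lambda\otimes\Z_\ell$, and $W_\ell$ as a subspace of $\cV_\ell$, for each $\ell\neq p$.

By \eqref{rel} and the definition of $u_0$, each of $u_0,\dots,u_{2g}$ is orthogonal to $\alpha$ modulo $w$. Each is also orthogonal to $N$. So on $H_1^{\dR}(\bar B_0)$,
\begin{equation}\label{anti}
\text{each $u_i$ anticommutes with $\alpha,e_1,\dots,e_{n+r}$ and commutes with $\cO$.}
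\end{equation}

\emph{Step 2: a lattice attached to $t$.} Fix an integral $\cO$-lattice $\cL\subset\cV$ independent of $x$, and put $\cL_t=\gamma_t^{-1}\cL\gamma_t$. By Lemma \ref{embed}(ii), there is a fixed positive integer $d$ such that
\[
L=d(m\Lambda\oplus\mu^\varepsilon\cO e_0)\subset\cL_t\qquad\text{for all }t.
\]
We also take $d(\Lambda,\Lambda)\subset\cO$. Since $m=s\mu$, it follows that $\alpha/m\in L_\ell^\vee$ for $\ell\neq p$.

Let $J_t\subset W$ be the integral $\cO$-lattice with completions
\[
J_{t,\ell}=\cL_{t,\ell}\cap W_\ell\quad(\ell\neq p),\qquad J_{t,p}=(\cO e_1\oplus\dots\oplus\cO e_{n+r}\oplus\cO\alpha)\otimes\Z_p.
\]
For $\ell\neq p$ put $Z_\ell=L_\ell\cap\alpha^\perp$. This is a lattice of rank $4g$ over $\Z_\ell$ in $W_\ell^\perp$, and it does not depend on $t$. Define
\[
\Delta=|\disc(\cL)\disc(L)\disc(\cO\alpha/m)|\ll(m^6\mu^{2\varepsilon}x)^g.
\]
By \eqref{perp}, $\disc(Z_\ell)$ divides $\disc(L)\disc(\cO\alpha/m)$ in $\Z_\ell$. Since $Z_\ell\subset\cL_{t,\ell}^\vee\cap W_\ell^\perp$, the same identity shows that $\disc(J_{t,\ell})$ divides $\disc(\cL)\disc(Z_\ell)$. At $p$, the numbers $\disc(J_t)$ and $\Delta$ have the same valuation. Hence
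\begin{equation}\label{disc}
\disc(J_t)\leq\Delta,\qquad\prod_{\ell\neq p}\#(Z_\ell^\vee/Z_\ell)\leq\Delta.
\end{equation}

\emph{Step 3: a partition.} We partition the $t$ with $p\nmid d_t$ in four stages.

First, sort them by the isometry class of $J_t$. By Lemma \ref{classes} and \eqref{disc}, this gives $O(\Delta^{(n+r+3)/2})$ parts. In each part fix a lattice $J\subset W$ and isometries $i_t:J_t\to J$. Extend $i_t$ to $\cV_\ell$ by the identity on $W_\ell^\perp$.

Second, sort by the family $(i_t\cL_{t,\ell})_{\ell\neq p}$. The lattice $i_t\cL_{t,\ell}$ lies between $J_\ell\oplus Z_\ell$ and its dual. Its quotient by $J_\ell\oplus Z_\ell$ embeds in $Z_\ell^\vee/Z_\ell$. So the family is determined by a subgroup with at most $4g$ generators in a fixed group of order at most $\Delta^2$. There are at most $\Delta^{8g}$ possibilities. In each new part choose a member $t_0$ and replace $i_t$ by $i_{t_0}^{-1}i_t$. Now $i_tJ_t=J_{t_0}$, and $i_t\cL_{t,\ell}=\cL_{t_0,\ell}$ for all $\ell\neq p$.

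Third, sort by the determinant and the spinor norm of $i_t$. The isometry $\operatorname{Ad}(\gamma_{t_0})\,i_t\operatorname{Ad}(\gamma_t)^{-1}$ stabilizes $\cL_\ell$ and has the same spinor norm as $i_t$. By Lemma \ref{refl}, this norm has even valuation at all primes of $F$ not dividing $2p\disc(\cL)$. So there are $O(1)$ possibilities. After choosing a new $t_0$ in each part as before, $i_t$ lifts to an element $\kappa_t\in\Spin(W)$.

Fourth, the element $\gamma_{t_0}\kappa_t\gamma_t^{-1}$ lies in the stabilizer of $\prod_{\ell\neq p}\cL_\ell$ in the adelic spin group of $\cV$. Consider the subgroup of this stabilizer that preserves $\prod_{\ell\neq p}S_\Z\otimes\Z_\ell$ and acts trivially modulo $3$. It has index $O(1)$. Indeed, its local factor is open in a compact group at every $\ell$, and is the whole stabilizer at almost all $\ell$ by Lemma \ref{refl}. Sort by the left coset of $\gamma_{t_0}\kappa_t\gamma_t^{-1}$.

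The total number of parts is $O(\Delta^{n/2+O_g(1)})$, which is within the asserted bound.

\emph{Step 4: each part has one reduction.} Let $t,t'$ be in the same part, and put $\kappa=\kappa_{t'}^{-1}\kappa_t\in\Spin(W)$. This element stabilizes $J_{t,p}=J_{t',p}$. By Lemma \ref{refl}, $\kappa^{\pm1}$ lies in the even Clifford algebra of that lattice. So $\kappa$ is a prime-to-$p$ quasi-isogeny of $\bar B_0$ that preserves the polarization. By \eqref{anti}, it commutes with every $u_i$.

Therefore
\[
\gamma_{t'}\kappa\gamma_t^{-1}:\bar B_t\longrightarrow\bar B_{t'}
\]
is a prime-to-$p$ quasi-isogeny respecting the polarizations and the marked endomorphisms. By the fourth stage, it identifies the Tate modules for all $\ell\neq p$, and also the level structures. It is thus an isomorphism, and $y_t,y_{t'}$ have the same reduction.
\end{proof}

\subsection{}
It remains to combine these estimates.

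\vspace{.1in}
\noindent\textbf{Proof of Theorem \ref{main2}.}
Put $M=\#\cT$. Since $x^{1/2}\leq m/\mu$, the bound in Proposition \ref{collide} is at most
\[
x^{C_1}m^{4gn}\mu^{(\varepsilon-1)gn}.
\]
By \eqref{size}, this is $O(x^{C_2}\mu^{-n}M)$ for both values of $\varepsilon$, where $C_2$ depends only on $g$. Fix $n>C_2/\delta$. For large $x$, the number of reductions in Proposition \ref{collide} is then at most $M/4$.

Each $d_t$ has $O(1)$ prime factors $p\geq x^{1/2}$. After removing $O(1)$ places from $\cP$, we may therefore assume that each $p_v$ divides $d_t$ for at most $M/4$ values of $t$. At every place above $\cP$, the points $y_t$ now fall into at most $M/2$ congruence classes. Lemma \ref{sieve} and Proposition \ref{indep} give
\[
\#\cP\cdot\log x\ll x^{1-2\delta}\log x,
\]
which proves the theorem.\qed

\vspace{.1in}
\noindent\textbf{Proof of Theorem \ref{main1}.}
There are $O(x^{1/2})$ places of norm at most $x$ and degree greater than one, so we consider only places $v$ of degree one. Choose a Galois number field $K'\supset K$ containing all conjugates of the commutant of $F$. For each $v$, choose a place $v'$ of $K'$ above it. If $p_v\mid N_{F/\Q}(a_v-c)$, then
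\begin{equation}\label{cong}
\tau(a_v)\equiv\tau(c)\pmod{v'}
\end{equation}
for some $\tau:F\to K'$. We may fix $\tau$ and $\sigma=\sigma_{v'}$, and discard finitely many places.

Suppose that $A$ is non-CM. Since $v$ has degree one, $\sigma$ fixes $K$, and the relative Frobenius $\pi$ is the Frobenius endomorphism of $A_v$. On the reduction of $H_\tau$ it kills $\Fil^1$ and has trace $\tau(a_v)$. Choose $\theta_\tau\in H_\tau\setminus\Fil^1$. Let $\eta$ be the linear form that kills $\Fil^1$ and has $\eta(\theta_\tau)=1$. With $\theta=\sigma^{-1}(\theta_\tau)$, the congruence \eqref{cong} reads $\eta(\varphi_{v'}\theta)\equiv\tau(c)$. So Theorem \ref{main2} applies.

Suppose instead that the commutant of $F$ is a CM field $F'$, with CM type $\Phi$. If the Frobenius at $v$ acts nontrivially on $F'$, then $\pi$ is $F'$-antilinear and $a_v=0$. As $c\neq0$, only finitely many such $v$ satisfy \eqref{cong}. Otherwise $\pi\in\cO_{F'}$. It acts by zero on the Lie algebra, so $\phi(\pi)\equiv0\pmod{v'}$ for all $\phi\in\Phi$. Let $\phi_0\in\Phi$ extend $\tau$. Then \eqref{cong} says that $\bar\phi_0(\pi)\equiv\tau(c)\pmod{v'}$.

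For a small constant $c_0>0$, consider the points
\[
y_{X,Y}=\frac1m\big((\phi(X))_{\phi\in\Phi},~\bar\phi_0(X)-\tau(c)Y\big)\in\mathbb A^{g+1}(K'),
\]
where $X\in\cO_{F'}$ has coordinates in $[0,c_0m]$ in a fixed $\Z$-basis, and $0\leq Y\leq\mu$. They have height $O(\log x)$. Take $\Gamma=\Phi(\cO_{F'})$ and let $\lambda$ be the coordinate $\phi_0$. A nonzero algebraic integer has norm at least one, so $(*)$ holds with $\Pi=1$ when $\delta$ is small. By Proposition \ref{interp}, with $\Theta$ the identity near the origin, the points impose independent conditions on forms of degree $O(x^{1-2\delta})$.

Let $p_v\leq x$ and $p_v\nmid m$. Then $y_{X,Y}$ and $y_{X+\pi,Y+1}$ are congruent at every place above $v'$. The coordinates of $\pi$ are $O(x^{1/2})=O(m/\mu)$. So the translate $(X+\pi,Y+1)$ stays in our range for all but a proportion $O(1/\mu)$ of the pairs $(X,Y)$. The number of congruence classes is therefore less than half the number of points. Lemma \ref{sieve}, applied over $K'$, completes the proof.\qed

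\end{document}
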